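\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\frac{1}{#1}\int_0^{#1}}

\title{Entropy dissipation and hydrodynamic limit for reshuffling models without detailed balance}
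\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study money exchanges between neighbors on $\Z^d$ in which the share that an agent takes from the pot is a random nonlinear function of the share it brought. In general such a dynamics is neither reversible nor of gradient type, and its equilibria have no known expression. For monotone rules that are either weakly nonlinear or weakly noisy, we prove in every dimension that wealth follows the heat equation on diffusive scales. More precisely, the configuration factorizes, in $\ell^1$ and at a polynomial rate, into the solution of this equation times a stationary random field. This field yields all translation invariant equilibria of finite mean. The proof uses no information on invariant measures. It combines an induction on time scales with an inequality bounding the cumulated effect of the nonlinearity by a dissipation of relative entropy.
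\end{abstract}

\section{Introduction}

The exchange models of econophysics describe a closed economy through random binary trades. Two questions are asked about each of them: which deterministic equation emerges when the population is large, and which distribution of wealth is eventually reached? In the uniform reshuffling model \cite{DY}, two agents pool their money and split it uniformly at random. When any two agents can meet, Cao, Jabin and Motsch \cite{CJM} treat both questions. They justify a Boltzmann-type equation and prove its entropic relaxation to the exponential law. Their entropy argument rests on the micro-reversibility of the trades.

Neither all-to-all interaction nor micro-reversibility has much reason to hold in an economy, and the latter is already lost when agents save \cite{CC}. In this work we drop both. There is one agent at each site of $\Z^d$, holding $X_t(i)\geq0$ dollars at time $t$. Each pair of neighbors $i,j$ trades at rate $1$ according to
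\begin{equation}\label{rule}
\big(X(i),X(j)\big)\leadsto\big(X(i)+X(j)\big)\,\big(F(r),\,1-F(r)\big),\qquad r=\frac{X(i)}{X(i)+X(j)},
\end{equation}
where $F\colon[0,1]\to[0,1]$ is a random function, drawn afresh at each trade. This is the general form of a conservative trade that does not depend on the unit of currency. Uniform reshuffling is the case $F\equiv U$ with $U\sim\mathrm{Uniform}[0,1]$. On a lattice it is the Kipnis--Marchioro--Presutti model of heat conduction \cite{KMP}, and a discrete version on graphs is studied in \cite{LR}. General rules \eqref{rule} belong to the class of energy exchange models of mechanical form introduced by Grigo, Khanin and Sz\'asz \cite{GKS}.

Much is known when $F$ is affine, as in the models with saving propensity \cite{CC} or immediate exchange \cite{HP}. We refer to \cite{MT,CF,CQS} for the mean-field setting. On a lattice, the expected wealth then solves a closed equation, and the configuration is the law of a random walk in an environment that is independent in time; see \cite{FF,BMP,BC} for such linear systems.

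For nonlinear $F$ this structure disappears, and the standard routes to a diffusive limit \cite{KLbook} are closed for two reasons. First, the current is in general not a discrete gradient, unlike in the models of \cite{FGHS}. Second, Varadhan's method for non-gradient systems \cite{V}, including its non-reversible extensions \cite{Ko}, is carried out in $L^2$ of a known invariant measure. Here no such measure is known. Accordingly, the estimates of \cite{GKS,Sa} for state-dependent exchanges assume reversibility. Hydrodynamic limits without explicit invariant measures are available for one-dimensional attractive systems on the hyperbolic scale \cite{BGRS}. On the diffusive scale, the closest result we know is due to Bricmont and Kupiainen \cite{BK}, who obtain diffusion by renormalization for weakly random conservative maps started from a small amount of energy. There the nonlinear terms fade as the energy spreads, whereas the nonlinearity in \eqref{rule} has the same relative strength at every density.

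Our main result is Theorem \ref{main}. It covers monotone rules that are close to affine, with noise of any size, and monotone rules of arbitrary curvature that are nearly fair between agents of equal wealth. We construct a constant $D>0$ and a stationary solution $\Xi$ of mean one such that, for every initial configuration $x$ of total wealth $1$,
\begin{equation}\label{intro}
\E\sum_{j\in\Z^d}\big|X_T(j)-(x*g_T)(j)\,\Xi_T(j)\big|\leq C\,(1+\HH(x))\,T^{-\alpha}.
\end{equation}
Here $g_T$ is the kernel of $\partial_t\rho=D\Delta\rho$, and $\HH(x)$ is the Shannon entropy of $x$, which is at most the logarithm of the number of agents holding money. This estimate answers both questions raised above, in every dimension. To our knowledge, it is the first diffusive hydrodynamic limit for a class of non-gradient dynamics whose invariant measures are unknown. The smallness assumption serves only to start an induction, and we do not know whether it can be removed.

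The key observation is that the relative entropy between a solution and a solution of the linearized dynamics dissipates enough to pay for all the nonlinear terms. Their total over a time $T$ is then of order $\log T$ rather than $T$. The monotonicity of this entropy is the data processing inequality, known for linear equations as the general relative entropy principle \cite{MMP}. We also borrow from \cite{KV,BDKY} the idea that a random walk with slowly growing entropy forgets its starting point.

The paper is arranged as follows. Section \ref{sec:model} contains the assumptions and the elementary properties of the dynamics. In section \ref{sec:entropy} we derive an approximate superposition principle from entropy dissipation. The induction on scales is carried out in section \ref{sec:memory}. The hydrodynamic limit and the convergence to equilibrium are stated and proved in section \ref{sec:hydro}. The initial step of the induction is left to the appendix.

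\section{The exchange dynamics and its properties}\label{sec:model}

The assumptions are listed in section \ref{subsec:assumptions}. In section \ref{subsec:flow} we interpret the linearized dynamics as the motion of a tagged dollar, for which section \ref{subsec:crude} gives some crude bounds.

We write $|\cdot|$ for the $\ell^1$ norm on $\R^d$, $W_1$ for the associated Wasserstein distance, and $\|\cdot\|$ for the norm of $\ell^1(\Z^d)$. The set of probability vectors on $\Z^d$ is $\cP$. For $x\in\cP$ we set
\[
\HH(x)=\sum_i x(i)\log\frac1{x(i)},\qquad I(x,i)=1+\log\frac1{x(i)}.
\]
Relative entropy is denoted by $\KL$, and $\kl(r'|r)$ is the relative entropy of two Bernoulli laws.

\subsection{Assumptions and examples}\label{subsec:assumptions}

Each edge $\{i,j\}$, with $j=i+e_\nu$, carries a Poisson process of rate $1$ on $\R$, whose points are marked by independent copies of a random $C^2$ function $F$. We call this family the \emph{noise}. At each point the trade \eqref{rule} is performed, with $r=1/2$ if the pot is empty. Let
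\[
F_r(r')=F(r)+F'(r)\,(r'-r)
\]
be the tangent to $F$ at $r$. The partial derivatives of the new wealth of $i$ with respect to $X(i)$ and $X(j)$ are $F_r(1)$ and $F_r(0)$. Given $\theta,\Gamma,\eps>0$, we assume:
\begin{itemize}
\item[(A1)] \emph{Symmetry.} The function $1-F(1-\cdot)$ has the same law as $F$.
\item[(A2)] \emph{Monotonicity and mixing.} Almost surely, $F_r(0)$ and $F_r(1)$ lie in $[0,1]$ for all $r$. With probability at least $\theta$, they lie in $[\theta,1-\theta]$ for all $r$.
\item[(A3)] \emph{Bounded curvature.} $\E\|F''\|_\infty\leq\Gamma$.
\item[(A4)] \emph{Smallness.} Either $\E\|F''\|_\infty\leq\eps$ or $\E|F(\frac12)-\frac12|\leq\eps$.
\end{itemize}
Assumptions (A1)--(A3) are always in force, and the constants $c,C$ depend only on $d,\theta,\Gamma$. Since $F'(r)=F_r(1)-F_r(0)$, (A2) gives
\begin{equation}\label{slope}
\|F'\|_\infty\leq1,\qquad \E\big[1-\|F'\|_\infty\big]\geq2\theta^2.
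\end{equation}

As a first example, take any $G\in C^2$ with $G(1-r)=-G(r)$, and
\[
F(r)=U+\lambda\,U(1-U)\,G(r),\qquad |\lambda|\,(\|G\|_\infty+\|G'\|_\infty)\leq\tfrac12.
\]
This is uniform reshuffling with a bargaining power that depends on relative wealth. It satisfies (A1)--(A3) with $\theta=1/8$, and (A4) for small $\lambda$. The mean current between fortunes $y,y'$ is $\frac{y-y'}2-\frac\lambda6(y+y')G(r)$. For $\lambda\neq0$, it has the gradient form $h(y)-h(y')$ only if $G$ is affine.

If $\lambda G\not\equiv0$, a trade also preserves no product of identical Gamma laws, which are the only candidates for a non-degenerate reversible product measure \cite{GKS}. Indeed, $F(r)$ has a density between $2/3$ and $2$, so a preserved Beta law for $r$ would have to be uniform. But for uniform $r$ we have $\E F(r)^2=\frac13+\frac{\lambda^2}{30}\int_0^1G^2>\frac13$.

A strongly nonlinear example is $F=(1-\lambda)G+\lambda U$ with small $\lambda>0$, where now $G$ is any deterministic rule satisfying (A1)--(A3). A saving propensity can be added to either example by taking a convex combination with the identity.

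\subsection{The flow and the tagged dollar}\label{subsec:flow}

Consider the lattice paths starting from a given site whose edges trade successively within a time interval of length $\tau$. The expected number of such paths with $n$ steps is at most $(2d\tau)^n/n!$. Hence
\begin{equation}\label{cone}
\PP(\text{one of these paths has more than $15d\tau$ steps})\leq e^{-\tau}.
\end{equation}
The same holds backward in time. The trades in $(s,t]$ therefore define a map $S_{s,t}$ on $[0,\infty)^{\Z^d}$, each coordinate of which involves finitely many trades. This map is homogeneous of degree one, order preserving by (A2), and it keeps finite supports finite.

Fix the noise and a configuration $x$ at time $s$. A \emph{tagged dollar} moves as follows. When its site takes part in a trade \eqref{rule} of the solution $S_{s,\cdot}x$, it goes to $i$ with probability $F_r(1)$ if it was at $i$, and with probability $F_r(0)$ if it was at $j$. Otherwise it goes to $j$. Let $P^x_{s,t}$ be its transition matrix, and write $P^x_{s,t}(i)$ for the row of index $i$. By construction and Euler's identity for homogeneous functions,
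\begin{equation}\label{euler}
S_{s,t}x=xP^x_{s,t},\qquad P^x_{s,u}=P^x_{s,t}\,P^{S_{s,t}x}_{t,u}.
\end{equation}
We omit $s$ when $s=0$. The evolution of a single fortune and its average are denoted by
\[
K_{s,t}(i)=S_{s,t}\delta_i,\qquad \mu_t=\E K_t(0).
\]
We regard $K_{s,t}$ as a stochastic matrix. By (A1), $\mu_t$ is invariant under the symmetries of the lattice, so it is centered and has a scalar covariance matrix. If $F$ is affine, then $P^x_{s,t}=K_{s,t}$ for every $x$.

\begin{lemma}\label{flow}
For any configurations $x,y$, with $x^\lambda=(1-\lambda)x+\lambda y$,
\begin{equation}\label{derivative}
S_ty-S_tx=\int_0^1(y-x)P_t^{x^\lambda}\,\dd\lambda.
\end{equation}
In particular $\|S_ty-S_tx\|\leq\|y-x\|$. If $(x,y)$ is a translation invariant pair of integrable random fields, independent of the noise in $(0,t]$, then
\[
\E S_tx(0)=\E x(0),\qquad \E|S_ty(0)-S_tx(0)|\leq\E|y(0)-x(0)|,
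\]
and for every cube $\Lambda$ of side $R$,
\begin{equation}\label{localize}
\E\|S_t(\one_\Lambda x)-\one_\Lambda S_tx\|\leq C\,t\,R^{d-1}\,\E x(0).
\end{equation}
\end{lemma}

\begin{proof}
For $0<\lambda<1$, the configuration $x^\lambda$ lies between two positive multiples of $x+y$. Thus the trades with an empty pot are the same for all these $\lambda$. Away from an empty pot a trade is $C^1$, and its Jacobian is the transition matrix of the tagged dollar. The chain rule gives \eqref{derivative}. The resulting contraction is the one of Crandall and Tartar \cite{CT}.

The next two claims follow from \eqref{euler} and \eqref{derivative}, because $\E\sum_if(i,0)=\E\sum_jf(0,j)$ for any random $f\geq0$ whose law is invariant under simultaneous translations.

In \eqref{localize}, the two configurations have the same expected mass, and $S_t(\one_\Lambda x)\leq S_tx$. The left side is thus twice the expected mass of $S_t(\one_\Lambda x)$ outside $\Lambda$. A tagged dollar is involved in trades at rate $2d$, so its displacement is dominated by a Poisson variable of mean $2dt$. Summing over its starting point gives the bound.
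\end{proof}

\subsection{Crude bounds}\label{subsec:crude}

From now on $T\geq3$ and $\kappa=d+6$.

\begin{lemma}\label{crude}
Let $v=P_t^x(i)$ with $t\leq3T$, and let $Y$ have law $v$ given the noise. Then $\E|Y-i|\leq2dt$ and
\begin{equation}\label{small}
\E\sum_j\min\big(v(j),T^{-\kappa}\big)\leq CT^{-3}.
\end{equation}
Moreover $\PP(v(Y)<T^{-\kappa})\leq CT^{-3}$, $\E I(v,Y)^3\leq C\log^3T$ and $\E\HH(v)\leq C\log T$.
\end{lemma}

\begin{proof}
The Poisson bound gives the first claim, as well as $\E(1+|Y-i|/T)^{d+1}\leq C$. By Cauchy--Schwarz, $\sum_j(\E v(j))^{1/2}\leq CT^{d/2}$. Hence, for every $m>0$,
\[
\PP(v(Y)<m)\leq\E\sum_j\min(v(j),m)\leq\sum_j\big(m\,\E v(j)\big)^{1/2}\leq C(mT^d)^{1/2}.
\]
The other claims follow, since $\E\HH(v)=\E I(v,Y)-1$.
\end{proof}

\section{Entropy dissipation and linearization}\label{sec:entropy}

We show in section \ref{subsec:defect} that the law of a tagged dollar almost solves the nonlinear dynamics, whatever the configuration in which it moves. Section \ref{subsec:superposition} turns this into an approximate superposition principle.

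\subsection{The dissipation controls the nonlinearity}\label{subsec:defect}

Fix $x\in\cP$ and $i$ with $x(i)>0$. Let $X_t=S_tx$ and $v_t=P_t^x(i)$. Only finitely many trades touch the support of $v$ in a bounded time interval, and we call their times $s_1<s_2<\cdots$.

Consider the $n$-th of them, on the edge $\{j,j'\}$ with $j'=j+e_\nu$. Just before it, let $w=v(j)+v(j')$, let $r'=v(j)/w$, and let $r$ be the corresponding ratio for $X$. The new value of $v(j)$ is $wF_r(r')$, whereas the rule \eqref{rule} applied to $v$ would give $wF(r')$. We call the difference
\[
q_n=w\,\big(F_r(r')-F(r')\big)
\]
the \emph{defect} of the trade.

\begin{lemma}\label{defect}
We have $\displaystyle\E\sum_{n\geq1}|q_n|\leq\frac{\Gamma}{8\theta^2}\log\frac1{x(i)}$.
\end{lemma}

\begin{proof}
The entropy $\KL(v_t|X_t)$ is non-negative and starts from $\log(1/x(i))$. The pair $\{j,j'\}$ contributes to it a term depending only on the two pots, which the trade preserves, plus $w\,\kl(r'|r)$.

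An affine map $L$ of $[0,1]$ into itself with slope $\pm\lambda$ can be written as
\begin{equation}\label{affine}
L(u)=\lambda u+(1-\lambda)u_0\qquad\text{or}\qquad L(u)=\lambda(1-u)+(1-\lambda)u_0,
\end{equation}
with $u_0\in[0,1]$. By convexity, $\kl(L(r')|L(r))\leq\lambda\,\kl(r'|r)$. Taking $L=F_r$ and using Pinsker's inequality, we see that the trade lowers the entropy by at least
\[
2\,(1-\|F'\|_\infty)\,w\,(r'-r)^2.
\]
Since $F$ is independent of the past, \eqref{slope} yields $4\theta^2\,\E\sum_nw(r'-r)^2\leq\log(1/x(i))$. On the other hand, $|q_n|\leq\frac12\|F''\|_\infty\,w(r'-r)^2$, and we conclude with (A3).
\end{proof}

\subsection{Approximate superposition}\label{subsec:superposition}

A defect is a transfer of money between two neighbors, so we need to measure the later effect of such a transfer. Call a triple $(x,i,i')$ \emph{$T$-admissible} if $x\in\cP$, $|i-i'|=1$ and $x(i),x(i')\geq T^{-\kappa}$. Define
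\begin{align*}
a(T)&=\frac1T+\sup\avg{T}\E\|P_t^x(i)-P_t^x(i')\|\,\dd t,\\
b(T)&=1+\sup\big|\E\langle P_t^x(i)-P_t^x(i'),\psi\rangle\big|.
\end{align*}
Both suprema run over $T$-admissible triples. The second one also runs over $t\leq T$ and $1$-Lipschitz functions $\psi$. For any pair of neighbors, admissible or not, the quantities in the suprema are bounded by $2$ and $1+4dT$ respectively.

\begin{lemma}\label{transfer}
Let $y,y'\in\cP$ satisfy $y'-y=q(\delta_j-\delta_{j'})$ with $|j-j'|=1$. Then
\[
\avg{T}\E\|S_ty'-S_ty\|\,\dd t\leq|q|\,a(T)+4\min(|q|,T^{-\kappa}),
\]
and, for $t\leq T$ and $1$-Lipschitz $\psi$,
\[
\big|\E\langle S_ty'-S_ty,\psi\rangle\big|\leq|q|\,b(T)+CT\min(|q|,T^{-\kappa}).
\]
\end{lemma}

\begin{proof}
Use \eqref{derivative}. The configuration $(1-\lambda)y+\lambda y'$ has mass at least $|q|\min(\lambda,1-\lambda)$ at both $j$ and $j'$. It is therefore admissible outside a set of values of $\lambda$ of measure at most $\min(1,2T^{-\kappa}/|q|)$. On that set we use the trivial bounds.
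\end{proof}

\begin{proposition}\label{comparison}
Let $x\in\cP$ and $x(i)>0$. Then
\begin{align}
\avg{T}\E\|P_t^x(i)-K_t(i)\|\,\dd t&\leq C\,I(x,i)\,a(T),\label{strong}\\
W_1\big(\E P_t^x(i),\,\mu_t(\cdot-i)\big)&\leq C\,I(x,i)\,b(T)\qquad\text{for }t\leq T.\label{weak}
\end{align}
Consequently,
\begin{equation}\label{superposition}
\avg{T}\E\|S_tx-xK_t\|\,\dd t\leq C\,(1+\HH(x))\,a(T).
\end{equation}
\end{proposition}

\begin{proof}
Let $y_n$ be the result of applying the trade at time $s_n$ to $v_{s_n-}$ with the nonlinear rule. The function $s\mapsto S_{s,t}v_s$ changes only at the times $s_n$, whence
\begin{equation}\label{telescope}
v_t-K_t(i)=\sum_{s_n\leq t}\big(S_{s_n,t}v_{s_n}-S_{s_n,t}y_n\big).
\end{equation}
The probability vectors $v_{s_n}$ and $y_n$ differ by a transfer of size $|q_n|$, and the noise after $s_n$ is independent of them. We apply Lemma \ref{transfer} to each term, conditionally on the past. The main contributions are summed by Lemma \ref{defect}. For the others, $|q_n|\leq w$ and \eqref{small} give
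\[
\E\sum_{s_n\leq T}\min(|q_n|,T^{-\kappa})\leq2d\int_0^T\E\sum_j\min(v_s(j),T^{-\kappa})\,\dd s\leq CT^{-2}.
\]
As $a(T)\geq1/T$ and $b(T)\geq1$, this proves \eqref{strong} and \eqref{weak}. Multiplying \eqref{strong} by $x(i)$ and summing gives \eqref{superposition}, thanks to \eqref{euler}.
\end{proof}

\begin{remark}
In \eqref{telescope} the errors are carried by the nonlinear flow started near $v$, and $x$ plays no further role. This is why the proposition holds even when $x(i)$ is far below $T^{-\kappa}$, a fact that we need in order to compare different scales.
\end{remark}

Finally, we introduce
\[
k_T(z)=\avg{T}\E\|K_t(0)-K_t(z)\|\,\dd t.
\]
By translation invariance, $k_T$ is even and subadditive on $\Z^d$. From \eqref{strong} we get
\begin{equation}\label{universal}
\bigg|\avg{T}\E\|P_t^x(j)-P_t^x(j')\|\,\dd t-k_T(j'-j)\bigg|\leq C\,\big(I(x,j)+I(x,j')\big)\,a(T).
\end{equation}
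The error here does not grow with $|j-j'|$. Choosing $x=\frac12(\delta_0+\delta_{e_\nu})$ and using subadditivity, we also obtain
\begin{equation}\label{klip}
k_T(z)\leq C\,|z|\,a(T).
\end{equation}

\section{Loss of memory}\label{sec:memory}

The bounds on $a$ and $b$ are stated in section \ref{subsec:mainmemory}, together with a bound that excludes the condensation of wealth. Sections \ref{subsec:absorb}--\ref{subsec:increments} provide the estimates linking one scale to much smaller ones. They are assembled in section \ref{subsec:induction}.

\subsection{Main result}\label{subsec:mainmemory}

Let $X_t=K_t(0)$ and $P_{s,t}=P_{s,t}^{X_s}$. Let $Y$ and $Y'$ be two tagged dollars of this solution, started at $0$ and independent given the noise. Given the noise, each of $Y_t$ and $Y'_t$ has law $X_t$. We write $Z_t$ for the first coordinate of $Y_t-Y_t'$, and set
\[
p(T,R)=\avg{T}\PP(|Z_t|\leq R)\,\dd t.
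\]

\begin{theorem}\label{memory}
There is $\eps=\eps(d,\theta,\Gamma)>0$ such that, under {\rm(A1)--(A4)}, for all $\eta>0$, $T\geq3$ and $R\geq1$,
\[
a(T)\leq C_\eta T^{-1/2+\eta},\qquad b(T)\leq C_\eta T^\eta,\qquad p(T,R)\leq C_\eta R\,T^{-1/2+\eta}.
\]
\end{theorem}

\subsection{Absorbing the nonlinear errors}\label{subsec:absorb}

For an admissible triple, the error in \eqref{universal} is of order $a(T)\log T$, which exceeds the quantity we want to estimate. We first let the two dollars merge during a short time, so that only their unmerged part pays this error.

\begin{lemma}\label{absorb}
There is $c_0>0$ such that, if $3\log T\leq\tau\leq T$ and $a(\tau)\log^2T\leq c_0$, then
\[
b(T)\leq C\tau,\qquad a(T)\leq\frac{C\tau}T+C\,a(\tau)\log T\max_{|z|\leq31d\tau}k_T(z).
\]
\end{lemma}

\begin{proof}
Let $(x,i,i')$ be $T$-admissible. Coupling the positive and negative parts of the difference, we write
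\[
P_\tau^x(i)-P_\tau^x(i')=\sum_{j,j'}\pi(j,j')\,(\delta_j-\delta_{j'}).
\]
Here $\pi\geq0$ has total mass $\frac12\|P_\tau^x(i)-P_\tau^x(i')\|$, and its marginals are bounded by $P_\tau^x(i)$ and $P_\tau^x(i')$. The function $t\mapsto\|P_t^x(i)-P_t^x(i')\|$ is non-increasing. Hence \eqref{universal} and \eqref{klip}, used at scale $\tau$, give
\begin{equation}\label{survive}
\E\sum\pi(j,j')\leq C\,a(\tau)\log T.
\end{equation}

Call $(j,j')$ regular if $|j-j'|\leq31d\tau$ and $S_\tau x\geq T^{-2\kappa}$ at both $j$ and $j'$. By \eqref{euler}, the rows $P_\tau^x(i)$ and $P_\tau^x(i')$ are bounded by $T^\kappa S_\tau x$. So \eqref{cone} and \eqref{small} show that the irregular pairs have expected $\pi$-mass at most $CT^{-3}$.

We now use the Markov property at time $\tau$, and \eqref{universal} for the regular pairs. Taking the supremum over admissible triples, we get
\[
a(T)\leq\frac{C\tau}T+C\,a(\tau)\log T\,\Big(\max_{|z|\leq31d\tau}k_T(z)+C\,a(T)\log T\Big).
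\]
The last term is absorbed by the left side when $c_0$ is small.

In the definition of $b(T)$, the times $t\leq\tau$ contribute at most $1+4d\tau$. For $t>\tau$, we condition again at time $\tau$. A regular pair contributes at most $|j-j'|+C\,b(T)\log T$ by \eqref{weak}, and any pair contributes at most $|j-j'|+4dT$. Moreover $\E\sum\pi(j,j')|j-j'|\leq1+4d\tau$. With \eqref{survive}, this gives
\[
b(T)\leq C\tau+C\,a(\tau)\,b(T)\log^2T.
\]
Since $b(T)$ is finite, the last term is absorbed as well.
\end{proof}

\subsection{Separation of two dollars}\label{subsec:separation}

Let $\cG_s$ be generated by the noise and the two dollars up to time $s$. Set $J_s=I(X_s,Y_s)$ and $M_s=\E[Y_T\mid\cG_s]$, and define $J'_s,M'_s$ in the same way from $Y'$. By Lemma \ref{crude}, for $s\leq3T$,
\begin{equation}\label{J}
\PP(J_s>1+\kappa\log T)\leq CT^{-3},\qquad\E J_s^3\leq C\log^3T.
\end{equation}
Since $\mu_{T-s}$ is centered, \eqref{weak} and the Markov property give
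\begin{equation}\label{martingale}
|M_s-Y_s|\leq C\,J_s\,b(T)\qquad\text{for }s\leq T.
\end{equation}
The increments of $M$ over intervals of length at most $1$ are thus bounded by $C\,b(T)\log T$ in $L^3$. As $M_0=0$ and $M_T=Y_T$, Burkholder's inequality yields
\begin{equation}\label{third}
\big(\E|Y_T|^3\big)^{1/3}\leq C\sqrt T\,b(T)\log T.
\end{equation}

\begin{lemma}\label{separation}
There are $c_1,C_1>0$ with the following property. Suppose that
\[
C_1\,b(T)\log T\leq R_0\leq\tau\leq T,\qquad a(\tau)\log T\leq c_1,\qquad p(\tau,R_0)\leq\tfrac1{100}.
\]
Then $p(T,R)\leq CR\,\tau^2/\sqrt T$ for all $R\geq\tau$.
\end{lemma}

\begin{proof}
Let $N$ be the first coordinate of the martingale $M-M'$, and let $f(u)=\sqrt{R^2+u^2}$. This function is convex, with $f''\geq c/R$ on $[-3R,3R]$. Therefore
\[
\E f(N_{s+h})-\E f(N_s)\geq\frac cR\,\PP(A_{s,h}),\qquad A_{s,h}=\big\{|N_s|\leq2R,\ |N_{s+h}-N_s|\geq1\big\}.
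\]
Since $\E f(N_s)$ is non-decreasing in $s$, integration gives, for $h\leq\tau$,
\begin{equation}\label{occupation}
\int_0^{T-\tau}\PP(A_{s,h})\,\dd s\leq CR\,\tau\,\E|Z_T|.
\end{equation}
By \eqref{third}, the right side is at most $CR\,\tau^2\sqrt T$.

We now bound $\PP(A_{s,h})$ from below. Let $B_s$ be the event that $J_s,J'_s\leq1+\kappa\log T$. If $C_1$ is large, then $R_0\geq4$ and $|N_s-Z_s|\leq R_0/8$ on $B_s$. For $v\in\cP$, let $Q(v)$ be the largest mass that $v$ gives to a slab $\{u\leq j_1\leq u+R_0\}$. The function $Q$ is $1$-Lipschitz for $\|\cdot\|$, and $\E Q(X_h)^2\leq\PP(|Z_h|\leq R_0)$. The two dollars are independent given the noise, so
\[
\PP\big(|Z_{s+h}-Z_s|\leq R_0/2\mid\cG_s\big)\leq\E\big[Q(P_{s,s+h}(Y_s))\mid\cG_s\big].
\]
On $B_s$, by \eqref{strong}, the average of the right side over $h\in[0,\tau]$ is at most
\[
p(\tau,R_0)^{1/2}+C\,a(\tau)\log T\leq\tfrac12,
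\]
provided $c_1$ is small. On $B_s\cap B_{s+h}$, the conditions $|Z_s|\leq R$ and $|Z_{s+h}-Z_s|>R_0/2$ imply $A_{s,h}$. Using \eqref{J}, we conclude that
\[
\avg{\tau}\PP(A_{s,h})\,\dd h\geq\tfrac12\,\PP(|Z_s|\leq R)-CT^{-3}.
\]
With \eqref{occupation}, this gives $p(T,R)\leq\tau/T+CT^{-3}+CR\,\tau^2/\sqrt T$, as required.
\end{proof}

\subsection{Entropy increments}\label{subsec:increments}

It remains to bound $k_T(z)$. We first do so for a random displacement. Pick $s$ uniformly in $[0,T]$. Let two tagged dollars of $X$ move together from $0$ until time $s$, and independently given the noise afterwards. Let $\Delta_h$ be the difference of their positions at time $s+h$.

\begin{lemma}\label{increments}
For $0\leq h\leq T$,
\[
\E k_T(\Delta_h)\leq C\sqrt{\frac{h\log T}T}+C\,a(T)\log T.
\]
If $F$ is affine, the last term can be omitted.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{KV,BDKY}. Fix the noise and a time $u\leq3T$, and let
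\[
\Phi(s)=\sum_iX_s(i)\,\HH\big(P_{s,u}(i)\big),\qquad0\leq s\leq u.
\]
By the Chapman--Kolmogorov equation,
\[
\Phi(s)-\Phi(s+h)=\sum_{i,j}X_s(i)\,P_{s,s+h}(i,j)\,\KL\big(P_{s+h,u}(j)\,\big|\,P_{s,u}(i)\big).
\]
Thus $\Phi$ decreases from $\HH(X_u)$ to $0$, and
\[
\int_0^{u-h}\big(\Phi(s)-\Phi(s+h)\big)\,\dd s\leq h\,\HH(X_u).
\]
Let $V,V'$ be the positions of the two dollars at time $s+h$. By Pinsker's inequality and the triangle inequality, the mean of $\|P_{s+h,u}(V)-P_{s+h,u}(V')\|^2$ given $s$ and the noise is at most $8(\Phi(s)-\Phi(s+h))$. We integrate over $s$ and $u=s+h+t$, and use $\E\HH(X_u)\leq C\log T$, to find
\[
\avg{T}\E\|P_{s+h,s+h+t}(V)-P_{s+h,s+h+t}(V')\|^2\,\dd t\leq\frac{Ch\log T}T.
\]
The lemma follows from Cauchy--Schwarz, \eqref{universal} applied at time $s+h$, and \eqref{J}. For affine $F$, the left side of \eqref{universal} vanishes.
\end{proof}

To pass to a prescribed displacement, we show that the law of $\Delta_h$ is almost invariant under small shifts.

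\begin{lemma}\label{shift}
Let $3\leq\tau_1\leq\tau_2\leq T$, and let $\Delta=\Delta_h$ with $h$ independent and uniform in $[0,\tau_2]$. Then
\begin{multline*}
\|\mathrm{Law}(\Delta)-\mathrm{Law}(\Delta+z)\|\leq2\,p(\tau_2,32d\tau_1)\\
+C\Big(\big(a(\tau_1)+a(\tau_2)\big)\log T+\frac{\tau_1}{\tau_2}+e^{-\tau_1}+|z|\,a(\tau_1)\Big).
\end{multline*}
Whenever the left side is at most $1$, we have $k_T(z)\leq4\,\E k_T(\Delta)$.
\end{lemma}

\begin{proof}
All errors below are $\ell^1$ distances between laws. By \eqref{strong} at time $s$ and \eqref{J}, we may replace $\Delta$ by $Y_h-Y'_h$, at a cost $C\,a(\tau_2)\log T$. At a further cost $2\tau_1/\tau_2$, we replace $h$ by $h+h'$, with $h'$ independent and uniform in $[0,\tau_1]$.

Using \eqref{strong} at time $h$, we then let the two dollars make their last moves according to $K_{h,h+h'}(Y_h)$ and $K_{h,h+h'}(Y_h')$. This costs $C\,a(\tau_1)\log T$.

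The event $|Z_h|\leq32d\tau_1$ has probability $p(\tau_2,32d\tau_1)$. Outside it, \eqref{cone} shows that these two kernels agree, up to probability $2e^{-\tau_1}$, with functions of the noise in two disjoint balls. Given $h$, $h'$ and $\cG_h$, the two moves therefore have joint law $\mu_{h'}\otimes\mu_{h'}$, up to an error $Ce^{-\tau_1}$. Shifting the first move by $z$ changes this law, on average over $h'$, by at most $k_{\tau_1}(z)\leq C|z|\,a(\tau_1)$. This proves the first claim.

For the second, let $m(w)=\min\big(\PP(\Delta=w),\PP(\Delta=w+z)\big)$, so that $\sum_wm(w)\geq\frac12$. Multiply $k_T(z)\leq k_T(w)+k_T(w+z)$ by $m(w)$ and sum over $w$.
\end{proof}

\subsection{Proof of the main result}\label{subsec:induction}

Say that a time $T$ is \emph{good} if
\[
a(T)\leq T^{-1/4}\qquad\text{and}\qquad p(T,T^{1/4})\leq\tfrac1{100}.
\]
The next proposition, proved in the appendix, is the only place where (A4) is used.

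\begin{proposition}\label{base}
There is $t_0=t_0(d,\theta,\Gamma)$ such that, under {\rm(A1)--(A4)}, every $T\in[t_0,1/\eps]$ is good.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{memory}]
Fix $0<\eta\leq1/100$ and put
\[
\tau_0=T^\eta,\qquad\tau_1=\tau_0^5,\qquad\tau_2=\tau_1^5\leq T^{1/4}.
\]
Suppose that these three times are good. The following holds for all $T$ larger than some $T_*(\eta,d,\theta,\Gamma)$.

First, Lemma \ref{absorb} applies with $\tau=\tau_0$, so
\begin{equation}\label{ind1}
b(T)\leq C\tau_0.
\end{equation}
Next, Lemma \ref{separation} applies with $\tau=\tau_1$ and $R_0=\tau_1^{1/4}=\tau_0^{5/4}$, so
\begin{equation}\label{ind2}
p(T,R)\leq CR\,\tau_1^2/\sqrt T\qquad\text{for }R\geq\tau_1.
\end{equation}
Finally, let $|z|\leq31d\tau_0$. We have $32d\tau_1\leq\tau_2^{1/4}$ and $|z|\,a(\tau_1)\leq C\tau_0^{-1/4}$, so the bound in Lemma \ref{shift} is less than $1$. Combining that lemma with Lemma \ref{increments} gives
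\[
k_T(z)\leq C\sqrt{\tau_2\log T/T}+C\,a(T)\log T.
\]
We insert this into Lemma \ref{absorb}. The resulting term $C\,a(\tau_0)\,a(T)\log^2T$ is at most $a(T)/2$, and therefore
\begin{equation}\label{ind3}
a(T)\leq C\sqrt{\tau_2\log T/T}.
\end{equation}

Now take $\eta=1/100$. Then \eqref{ind2} and \eqref{ind3} give $p(T,T^{1/4})\leq CT^{-3/20}$ and $a(T)\leq CT^{-3/8}\sqrt{\log T}$. After increasing $T_*$, they show that $T$ is good.

Let $t_1=\max(t_0,T_*)$ and $\eps=t_1^{-100}$. All times in $[t_1,t_1^{100}]$ are good by Proposition \ref{base}. If all times in $[t_1,A]$ are good, with $A\geq t_1^{100}$, then so are those in $[A,A^4]$, because their $\tau_0,\tau_1,\tau_2$ lie in $[t_1,A]$. Hence every $T\geq t_1$ is good.

It follows that \eqref{ind1}--\eqref{ind3} hold for arbitrarily small $\eta$ and all large $T$. Since $p(T,R)\leq p(T,R\tau_1)$, the theorem follows after renaming $\eta$.
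\end{proof}

\section{Hydrodynamic limit and convergence to equilibrium}\label{sec:hydro}

The results are stated in section \ref{subsec:statement}. We prove that a single fortune spreads into a Gaussian in section \ref{subsec:single}, construct the stationary field in section \ref{subsec:stationary}, and conclude in section \ref{subsec:final}.

\subsection{Statement of the results}\label{subsec:statement}

Given $D>0$, let $g_t(j)$ be the mass that the Gaussian law $\mathcal N(0,2Dt\,\mathrm{Id})$ gives to the unit cube centered at $j$. Let $\one$ be the configuration in which every agent has one dollar.

\begin{theorem}\label{main}
For every $d\geq1$ and $\theta,\Gamma>0$, there is $\eps>0$ such that the following holds under {\rm(A1)--(A4)}.
\begin{itemize}
\item[(i)] The limit $\Xi_t(j)=\lim_{s\to-\infty}S_{s,t}\one(j)$ exists in $L^1$. The field $\Xi$ is stationary in space and time, has mean $1$, and satisfies $\Xi_t=S_{s,t}\Xi_s$.
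\item[(ii)] There are $D>0$ and $\alpha=\alpha(d)>0$ such that, for all $x\in\cP$ and $T\geq3$,
\[
\E\big\|S_Tx-(x*g_T)\,\Xi_T\big\|\leq C\,(1+\HH(x))\,T^{-\alpha}.
\]
\end{itemize}
\end{theorem}

Under the same assumptions, we deduce the limit equation and the equilibria.

\begin{corollary}[Hydrodynamic limit]\label{hydro}
Let $x^N\in\cP$ be such that $\sum_jx^N(j)\,\delta_{j/N}$ converges weakly to a probability measure $\rho_0$ on $\R^d$. Let $\rho_t$ be the solution of $\partial_t\rho=D\Delta\rho$ started from $\rho_0$. Then, for $t>0$ and every bounded Lipschitz function $\varphi$,
\[
\sum_jS_{N^2t}x^N(j)\,\varphi(j/N)\xrightarrow[N\to\infty]{}\int\varphi\,\dd\rho_t\qquad\text{in }L^1.
\]
\end{corollary}

\begin{corollary}[Convergence to equilibrium]\label{equilibrium}
Let $x$ be a translation invariant random configuration, independent of the noise, with $\E x(0)<\infty$. Let $\bar x$ be its spatial average. Then
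\[
\E\big|S_Tx(0)-\bar x\,\Xi_T(0)\big|\xrightarrow[T\to\infty]{}0.
\]
In particular, the translation invariant stationary laws of finite mean are exactly the laws of $m\,\Xi_0$, with $m\geq0$ integrable and independent of $\Xi_0$.
\end{corollary}

\begin{remark}
For uniform reshuffling, $D=1/2$ and the $\Xi_0(j)$ are independent exponential variables. In general, the law of $\Xi_0$ takes the place of the Boltzmann--Gibbs distribution, and we have no closed formula for it or for $D$.
\end{remark}

\subsection{Spreading of a single fortune}\label{subsec:single}

We take $\eps$ from Theorem \ref{memory} and set $\beta=1/(12d+18)$.

\begin{proposition}\label{clt}
There is $D>0$ such that $\E W_1(K_t(0),g_t)\leq CT^{1/2-\beta}$ for all $t\leq T$.
\end{proposition}

\begin{proof}
It suffices to treat large $t=T$.

\emph{Step 1: the mean $\mu_T$.} By \eqref{weak}, Lemma \ref{crude} and Theorem \ref{memory},
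\begin{equation}\label{semigroup}
W_1(\mu_{t+u},\mu_t*\mu_u)\leq C\,(1+\E\HH(X_t))\,b(T)\leq C_\eta T^\eta\qquad\text{for }t,u\leq T.
\end{equation}
Let $n=\lceil T^{3/7}\rceil$ and $t=T/n$. Iterating \eqref{semigroup} gives $W_1(\mu_T,\mu_t^{*n})\leq C_\eta nT^\eta$.

We compare $\mu_t^{*n}$ with the Gaussian of the same covariance by Lindeberg's replacement, after mollifying the Lipschitz test function at scale $\ell$. The error is at most $C\ell+Cn\,\E|Y_t|^3/\ell^2$. For the best $\ell$, this is $C(n\,\E|Y_t|^3)^{1/3}\leq C_\eta T^{3/7+\eta}$ by \eqref{third}. Hence there are numbers $\sigma_T\geq0$ with
\[
W_1\big(\mu_T,\mathcal N(0,\sigma_T^2\,\mathrm{Id})\big)\leq CT^{4/9}.
\]
The $W_1$ distance between two such Gaussians is proportional to the difference of their standard deviations. So \eqref{semigroup} implies, for large $t,u$,
\[
\big|\sigma_{t+u}-(\sigma_t^2+\sigma_u^2)^{1/2}\big|\leq C(t+u)^{4/9}.
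\]
Taking $u=t$ and summing a geometric series, we see that $\sigma(t)=\lim_k2^{-k/2}\sigma_{2^kt}$ exists, and that $|\sigma_T-\sigma(T)|\leq CT^{4/9}$. The function $\sigma^2$ is additive and non-negative, so $\sigma(t)^2=2Dt$ for some $D\geq0$. This proves
\begin{equation}\label{annealed}
W_1(\mu_T,g_T)\leq CT^{4/9}.
\end{equation}
If $D$ were $0$, we would have $\E|Z_t|\leq CT^{4/9}$ for $t\leq T$, and thus $p(T,2CT^{4/9})\geq\frac12$. This contradicts Theorem \ref{memory}.

\emph{Step 2: fluctuations.} Let $\psi$ be $1$-Lipschitz. The conditional expectation of $\langle X_T,\psi\rangle$ given the noise up to time $s$ is a square integrable martingale of a Poisson filtration. Its variance is therefore the expected sum of its squared jumps. A trade on an edge $e$ transfers at most the pot $w_e$. By Lemma \ref{transfer}, the corresponding squared jump is at most
\[
2\,w_e^2\,b(T)^2+CT^{2-\kappa}w_e.
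\]
At time $s$, we have $\sum_ew_e=2d$ and $\E\sum_ew_e^2\leq4d\,\E\sum_jX_s(j)^2\leq4d\,\PP(Z_s=0)$. Hence
\begin{equation}\label{variance}
\mathrm{Var}\langle X_T,\psi\rangle\leq C\,b(T)^2\,T\,p(T,1)+C\leq CT^{1/2+\beta}.
\end{equation}

Let $\ell=T^{1/2-\beta}$ and $R=T^{1/2+2\beta}$. Let $(\chi_z)_{z\in\ell\Z^d}$ be the partition of unity by products of tent functions of width $2\ell$. If $\psi(0)=0$, then $|\psi(z)|\leq|z|$ and $|\psi-\sum_z\psi(z)\chi_z|\leq d\ell$. It follows that
\[
W_1(X_T,\mu_T)\leq2d\ell+\sum_z|z|\,\big|\langle X_T-\mu_T,\chi_z\rangle\big|.
\]
By \eqref{variance}, the terms with $|z|\leq R$ have total expectation at most $C(R/\ell)^{d+1}T^{1/4+\beta/2}$, which equals $CT^{1/2-\beta}$. By \eqref{third}, the others contribute at most $C\,\E|Y_T|^2/R\leq CT^{1/2-\beta}$. We conclude with \eqref{annealed}, since $4/9<1/2-\beta$.
\end{proof}

\subsection{Construction of the stationary field}\label{subsec:stationary}

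The next lemma allows us to replace the remote past of the dynamics by the heat flow.

\begin{lemma}\label{restart}
For $x\in\cP$, $0\leq u\leq T$ and $3\leq\tau\leq T$,
\[
\E\big\|S_{0,u+\tau}x-S_{u,u+\tau}(x*g_u)\big\|\leq C\,(1+\HH(x))\,\frac T\tau\,T^{-\beta/2}.
\]
\end{lemma}

\begin{proof}
By $\ell^1$ contraction, the left side can only increase if we replace $\tau$ by $t$ and average over $t\in[0,\tau]$. We make four successive replacements, and record their costs in this averaged norm.
\begin{enumerate}
\item Replace $S_{0,u+t}x$ by $\sum_ix(i)K_{0,u+t}(i)$. By \eqref{superposition} at scale $2T$, the cost is at most $C\,(1+\HH(x))\,a(2T)\,T/\tau$.
\item Replace $K_{0,u+t}(i)=S_{u,u+t}K_{0,u}(i)$ by $K_{0,u}(i)K_{u,u+t}$. By \eqref{superposition} and Lemma \ref{crude}, the cost is at most $C\,a(\tau)\log T$.
\item Replace $K_{0,u}(i)$ by $g_u(\cdot-i)$. By \eqref{klip} and an optimal coupling, the cost is at most $C\,a(\tau)\,\E W_1(K_u(0),g_u)\leq C\,a(\tau)\,T^{1/2-\beta}$.
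\item The sum over $i$ is now $(x*g_u)K_{u,u+t}$. Replace it by $S_{u,u+t}(x*g_u)$. Since $\HH(x*g_u)\leq\HH(x)+C\log T$, the cost is at most $C\,(\HH(x)+\log T)\,a(\tau)$.
\end{enumerate}
Theorem \ref{memory} gives $a(2T)\leq CT^{-1/2+\beta/2}$ and $a(\tau)\leq C(T/\tau)\,T^{-1/2+\beta/2}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $y$ be the uniform probability on a cube of side $\lceil T^2\rceil$. By \eqref{localize},
\begin{equation}\label{cube}
\E\|S_ty-y\,S_t\one\|\leq C/T\qquad\text{for }t\leq2T.
\end{equation}
Moreover $\HH(y)\leq C\log T$, and $\|y*g_u-y\|\leq C/T$ for $u\leq T$. Translation invariance and Lemma \ref{restart} with $\tau=T$ then give, for $u\leq T$,
\[
\E\big|S_{-T-u,0}\one(0)-S_{-T,0}\one(0)\big|=\E\big\|y\,(S_{0,u+T}\one-S_{u,u+T}\one)\big\|\leq CT^{-\beta/3}.
\]
Summing over dyadic times shows that the limit exists, with
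\begin{equation}\label{rate}
\E\big|\Xi_0(0)-S_{-T,0}\one(0)\big|\leq CT^{-\beta/3}.
\end{equation}
Stationarity is inherited from the noise. The other two properties follow from Lemma \ref{flow}.
\end{proof}

\subsection{Proof of the hydrodynamic limit}\label{subsec:final}

We write $\|\nabla y\|=\max_\nu\|y-y(\cdot-e_\nu)\|$.

\begin{proof}[Proof of Theorem \ref{main} (ii)]
We first treat slowly varying data. Let $\Theta_t(j)=\sum_iK_t(i,j)$. For $y\in\cP$, $\tau\geq3$ and $t\leq\tau$, the bound \eqref{annealed} gives
\[
\E\|yK_t-y\,\Theta_t\|\leq\sum_z\mu_t(z)\,\|y-y(\cdot-z)\|\leq C\sqrt\tau\,\|\nabla y\|.
\]
Together with \eqref{superposition}, this yields
\begin{equation}\label{slow}
\avg{\tau}\E\|S_ty-y\,\Theta_t\|\,\dd t\leq C\,(1+\HH(y))\,\tau^{-1/3}+C\sqrt\tau\,\|\nabla y\|.
\end{equation}
Apply \eqref{slow} to the uniform probability on a cube of side $\lceil\tau^2\rceil$, and compare with \eqref{cube}. We find that the average of $\E|S_t\one(0)-\Theta_t(0)|$ over $[0,\tau]$ is at most $C\tau^{-1/4}$. Hence, for every $y\in\cP$, there is a deterministic $t\in[\tau/2,\tau]$ such that
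\begin{equation}\label{slow2}
\E\|S_ty-y\,S_t\one\|\leq C\,(1+\HH(y))\,\tau^{-1/4}+C\sqrt\tau\,\|\nabla y\|.
\end{equation}

We may assume that $T$ is large. Take $y=x*g_T$ and $\tau=T^{1-\beta/4}$, choose $t$ as in \eqref{slow2}, and let $u=T-t$. Elementary bounds on Gaussians give
\[
\|\nabla y\|\leq C/\sqrt T,\qquad\|x*g_u-y\|\leq C\tau/T,\qquad\HH(y)\leq\HH(x)+C\log T.
\]
Consider the five configurations
\[
S_Tx,\qquad S_{u,T}(x*g_u),\qquad S_{u,T}y,\qquad y\,S_{u,T}\one,\qquad y\,\Xi_T.
\]
We estimate the expected distances between consecutive ones by Lemma \ref{restart}, the $\ell^1$ contraction, \eqref{slow2} and \eqref{rate}, in this order. Each is at most $C\,(1+\HH(x))\,T^{-\beta/8}$. This proves (ii) with $\alpha=\beta/8$.
\end{proof}

For the corollaries we use the ergodic theorem in the following form. Let $\zeta$ be a translation invariant integrable field with spatial average $\bar\zeta$. If $w^n$ are deterministic weights with $\|w^n\|$ bounded and $\|\nabla w^n\|\to0$, then
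\begin{equation}\label{ergodic}
\langle w^n,\zeta-\bar\zeta\rangle\to0\qquad\text{in }L^1.
\end{equation}
Indeed, replacing $\zeta$ by its averages over cubes of a fixed large side costs $O(\|\nabla w^n\|)$.

\begin{proof}[Proof of Corollary \ref{hydro}]
By tightness and $\ell^1$ contraction, we may replace $x^N$ by its normalized restriction to $\{|j|\leq N^2\}$. Then $\HH(x^N)\leq C\log N$. By Theorem \ref{main} with $T=N^2t$, the sum in the statement equals $\langle w^N,\Xi_T\rangle+o(1)$ in $L^1$, where $w^N=(x^N*g_T)\,\varphi(\cdot/N)$. As a translation covariant function of the noise, $\Xi_T$ is ergodic, and its law does not depend on $T$. So \eqref{ergodic} lets us replace $\Xi_T$ by $1$. Finally, $\sum_jw^N(j)\to\int\varphi\,\dd\rho_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equilibrium}]
Let $\Lambda$ be a cube of side $\lceil T^2\rceil$. Conditionally on $x$, Theorem \ref{main} and homogeneity apply to $\one_\Lambda x$. They give
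\[
\E\big\|S_T(\one_\Lambda x)-((\one_\Lambda x)*g_T)\,\Xi_T\big\|\leq C\,|\Lambda|\,\E x(0)\,T^{-\alpha}\log T.
\]
By \eqref{localize} and its analogue for the convolution with $g_T$, we may move $\one_\Lambda$ outside both terms at a cost $O(|\Lambda|/T)$. Dividing by $|\Lambda|$, we obtain
\[
\E\big|S_Tx(0)-(x*g_T)(0)\,\Xi_T(0)\big|\to0.
\]
By \eqref{ergodic}, $(x*g_T)(0)\to\bar x$ in $L^1$. Since $\Xi_T$ is independent of $x$, the convergence follows. If the law of $x$ is stationary, it must therefore be that of $\bar x\,\Xi_0$. Conversely, the law of $m\,\Xi_0$ is stationary by homogeneity.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{base}}

We compare the dynamics with that of the affine rule $F^0=F_{1/2}$, driven by the same noise. This rule satisfies (A1)--(A3), and a superscript $0$ marks the objects attached to it.

\emph{Step 1: the affine rule.} In Lemma \ref{increments}, we have $\PP(\Delta_1=e_\nu)\geq c$. To see this, ask that the edge in direction $e_\nu$ at the common position trades exactly once, with the second property in (A2), that no adjacent edge trades, and that only the first dollar crosses. Hence
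\begin{equation}\label{k0}
k_T^0(e_\nu)\leq C\sqrt{\log T/T}.
\end{equation}
By (A1), a tagged dollar of the affine rule crosses all adjacent edges at the same constant rate, whatever the configuration. Thus $Z^0$ is a martingale and $\E|Z_T^0|\leq C\sqrt T$. Forcing one trade as above shows that $\PP(|Z^0_{s+1}-Z^0_s|\geq1\mid\cG_s)\geq c$. The derivation of \eqref{occupation}, with $N=Z^0$ and $h=\tau=1$, then gives
\begin{equation}\label{p0}
p^0(T,R)\leq CR/\sqrt T\qquad\text{for }R\geq1.
\end{equation}

\emph{Step 2: defects relative to the affine rule.} Let $T\leq1/\eps$, $x\in\cP$ and $x(i)\geq T^{-\kappa}$. We keep the notation of section \ref{subsec:defect}, and set $q_n^0=w\,(F_r(r')-F^0(r'))$. All sums below run over $s_n\leq T$. Note that $\E\sum w=2dT$. We claim that
\begin{equation}\label{defect0}
\E\sum|q_n^0|\leq C\log^2T.
\end{equation}
If $\E\|F''\|_\infty\leq\eps$, this follows from $|q_n^0|\leq w\|F''\|_\infty$.

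Suppose instead that $\E|F(\frac12)-\frac12|\leq\eps$. The $n$-th trade increases $\HH(v)$ by
\[
w\,\Big(\kl(r'|\tfrac12)-\kl\big(F_r(r')\,|\,\tfrac12\big)\Big).
\]
By (A2), the ratios $F(u)/u$ and $(1-F(u))/u$ are non-increasing, while $F(u)/(1-u)$ and $(1-F(u))/(1-u)$ are non-decreasing. So every secant line of $F$ maps $[0,1]$ into itself. Write the secant through the abscissas $r'$ and $\frac12$ in the form \eqref{affine}. Then $\lambda\leq\|F'\|_\infty$ and $(1-\lambda)(u_0-\frac12)=F(\frac12)-\frac12$. Convexity and the bound $\kl(u_0|\frac12)\leq2|u_0-\frac12|$ give
\[
\kl\big(F(r')\,|\,\tfrac12\big)\leq\|F'\|_\infty\,\kl(r'|\tfrac12)+2\,\big|F(\tfrac12)-\tfrac12\big|.
\]
Next, changing the argument of $\kl(\cdot|\frac12)$ by $u$ changes its value by at most
\[
u\,\big(1+\log(1/u)\big)\leq3u\log T+2/T.
\]
We use this with $u=|q_n|/w$. By Pinsker's inequality, the increase of $\HH(v)$ is at least
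\[
2\,(1-\|F'\|_\infty)\,w\,(r'-\tfrac12)^2-2w\,\big|F(\tfrac12)-\tfrac12\big|-3|q_n|\log T-2w/T.
\]
We sum over the trades and take expectations. Using \eqref{slope}, Lemma \ref{defect}, $\E\HH(v_T)\leq C\log T$ and $\eps T\leq1$, we find
\[
\E\sum w\,(r'-\tfrac12)^2\leq C\log^2T.
\]
Since $|q_n^0|\leq|q_n|+\frac12\|F''\|_\infty\,w\,(r'-\frac12)^2$, the claim \eqref{defect0} follows.

\emph{Step 3: conclusion.} The flow of $F^0$ is linear. Writing $\{j_n,j_n'\}$ for the edge of the $n$-th trade, Duhamel's formula reads
\[
P_t^x(i)-K_t^0(i)=\sum_{s_n\leq t}q_n^0\,\big(K^0_{s_n,t}(j_n)-K^0_{s_n,t}(j_n')\big).
\]
By \eqref{k0} and \eqref{defect0}, the average of $\E\|P_t^x(i)-K_t^0(i)\|$ over $[0,T]$ is at most $CT^{-1/2}\log^3T$. Combining this with \eqref{k0} and \eqref{p0}, we arrive at
\[
a(T)\leq CT^{-1/2}\log^3T,\qquad p(T,T^{1/4})\leq CT^{-1/4}+CT^{-1/2}\log^3T.
\]
The constants do not depend on $\eps$, so $T$ is good as soon as $t_0(d,\theta,\Gamma)\leq T\leq1/\eps$. \qed

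\begin{thebibliography}{99}
\small
\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, and E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.}, 34, 2006.
\bibitem{BC} G. Barraquand and F. Casini. Convergence of the KMP model to the KPZ equation. arXiv:2507.19222, 2025.
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43, 2015.
\bibitem{BMP} C. Boldrighini, R. A. Minlos, and A. Pellegrinotti. Almost-sure central limit theorem for a Markov model of random walk in dynamical random environment. \emph{Probab. Theory Related Fields}, 109, 1997.
\bibitem{BK} J. Bricmont and A. Kupiainen. Diffusion in energy conserving coupled maps. \emph{Comm. Math. Phys.}, 321, 2013.
\bibitem{CJM} F. Cao, P.-E. Jabin, and S. Motsch. Entropy dissipation and propagation of chaos for the uniform reshuffling model. arXiv:2104.01302, 2021.
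\bibitem{CQS} P. Caputo, M. Quattropani, and F. Sau. A universal cutoff phenomenon for mean-field exchange models. arXiv:2506.12816, 2025.
\bibitem{CC} A. Chakraborti and B. K. Chakrabarti. Statistical mechanics of money: how saving propensity affects its distribution. \emph{Eur. Phys. J. B}, 17, 2000.
\bibitem{CF} R. Cortez and J. Fontbona. Quantitative propagation of chaos for generalized Kac particle systems. \emph{Ann. Appl. Probab.}, 26, 2016.
\bibitem{CT} M. G. Crandall and L. Tartar. Some relations between nonexpansive and order preserving mappings. \emph{Proc. Amer. Math. Soc.}, 78, 1980.
\bibitem{DY} A. Dragulescu and V. M. Yakovenko. Statistical mechanics of money. \emph{Eur. Phys. J. B}, 17, 2000.
\bibitem{FF} P. A. Ferrari and L. R. G. Fontes. Fluctuations of a surface submitted to a random average process. \emph{Electron. J. Probab.}, 3, 1998.
\bibitem{FGHS} C. Franceschini, P. Gon\c{c}alves, K. Hayashi, and M. Sasada. Hydrodynamic limit for some gradient and attractive spin models. arXiv:2505.11092, 2025.
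\bibitem{GKS} A. Grigo, K. Khanin, and D. Sz\'asz. Mixing rates of particle systems with energy exchange. \emph{Nonlinearity}, 25, 2012.
\bibitem{HP} E. Heinsalu and M. Patriarca. Kinetic models of immediate exchange. \emph{Eur. Phys. J. B}, 87, 2014.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11, 1983.
\bibitem{KLbook} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{KMP} C. Kipnis, C. Marchioro, and E. Presutti. Heat flow in an exactly solvable model. \emph{J. Stat. Phys.}, 27, 1982.
\bibitem{Ko} K. Komoriya. Hydrodynamic limit for asymmetric mean zero exclusion processes with speed change. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 34, 1998.
\bibitem{LR} N. Lanchier and S. Reed. Rigorous results for the distribution of money on connected graphs. \emph{J. Stat. Phys.}, 171, 2018.
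\bibitem{MT} D. Matthes and G. Toscani. On steady distributions of kinetic models of conservative economies. \emph{J. Stat. Phys.}, 130, 2008.
\bibitem{MMP} P. Michel, S. Mischler, and B. Perthame. General relative entropy inequality: an illustration on growth models. \emph{J. Math. Pures Appl.}, 84, 2005.
\bibitem{Sa} M. Sasada. Spectral gap for stochastic energy exchange model with nonuniformly positive rate function. \emph{Ann. Probab.}, 43, 2015.
\bibitem{V} S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals}. Longman, 1993.
\end{thebibliography}

\end{document}
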